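# The satisfiability transition of random $k$-SAT is Gaussian for large $k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H_n$ be the number of random $k$-clauses on $n$ variables at which satisfiability is first lost. For every sufficiently large fixed $k$, we prove that $(H_n-\alpha_*n)/\sqrt n$ converges to a centred normal law. Here $\alpha_*$ is the survey propagation threshold. The limiting variance is explicit and asymptotic to $(k\ln2)^2/2$. This determines the finite-size scaling function of random $k$-SAT for large $k$. The proof is a rigorous cavity method for the number of solution clusters, and it also gives a new proof of the Ding–Sly–Sun theorem.

## 1. Introduction

A *$j$-clause* is an ordered disjunction of $j$ literals on distinct variables. Add independent uniform $k$-clauses on $n$ variables one at a time, and let $H_n$ be the length of the first unsatisfiable prefix.

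Kirkpatrick and Selman [KS] proposed that the rescaled probability of unsatisfiability has a limit curve, which approaches $\exp(-2^{-y})$ as $k\to\infty$. Wilson [Wi] disproved their scaling exponents. Istrate [Is] pointed out that the rescaled curves might still converge as $k\to\infty$, and proved such a statement for random Horn formulas as a solvable substitute. We answer the question for $k$-SAT itself.

**Previous results.**

- *Location.* Friedgut [Fr] proved that the transition is sharp. Ding, Sly and Sun [DSS] proved for large $k$ that $H_n/n$ tends to the value $\alpha_*$ predicted in [MPZ, MMZ]. Carenini [Ca] proved that a limit exists for every $k\ge3$ (see also [O1]). Panchenko [Pa] characterised it variationally, and Achlioptas and Vorobyev [AV] showed that it is at most the predicted value.
- *Width.* Wilson [Wi] showed that the window has width $\Omega(\sqrt n)$. Carenini [Ca] proved the upper bound $O(n^{1/2+1/k})$. OpenAI [O2, O3] proved $\operatorname{Var}H_n=\Theta(n)$ for all $k\ge3$.

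These results do not give a limit law, the constant in the width, or the centre of the window to within $o(\sqrt n)$. We obtain all three for large $k$.

**The constants.** For $Y\ge0$ write $y=1-e^{-Y}$, and put
$$u(Y_1,\dots,Y_j)=-\ln(1-y_1\cdots y_j),\qquad G(a,b)=\ln(e^a+e^b-1)-b .$$
Let $\alpha\in[\alpha_0,\alpha_1]:=[2^k\ln2-k,\ 2^k\ln2+1]$ and $d=k\alpha/2$. Given a law $\nu$ on $[0,\infty)$, let the $Y_i$ be i.i.d. with law $\nu$. Let $A,A'$ be independent, each a sum of $\mathrm{Po}(d)$ independent copies of $u(Y_1,\dots,Y_{k-1})$. Define
$$T_\alpha\nu=\text{law of }G(A,A'),\qquad \theta(\nu)=\mathbb E\,u(Y_1,\dots,Y_k),$$
$$\mathcal B_\alpha(\nu)=\mathbb E[G(A,A')-A]+(k-1)\alpha\,\theta(\nu).$$
These are the survey propagation recursion and its complexity functional, in logarithmic coordinates. We show that $\nu_\alpha=\lim_jT_\alpha^j\delta_{\ln2}$ exists, and that $\Sigma(\alpha)=\mathcal B_\alpha(\nu_\alpha)$ has a unique zero $\alpha_*$. This is the constant of [DSS]. Put $\theta_\alpha=\theta(\nu_\alpha)$.

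Let $\mathcal T$ be the following random tree formula. Its root is a $k$-clause. Each variable has $\mathrm{Po}(2d)$ child clauses, each containing $k-1$ new variables. All signs are uniform.

For a literal $\ell$ define messages $Y^0_\ell=\ln2$ and $Y^{j+1}_\ell=G(A,A')$. Here $A$ is the sum, over child clauses containing $\neg\ell$, of $u$ applied to the messages $Y^j$ of their other literals. Likewise $A'$ is the sum over child clauses containing $\ell$. Let $U^j$ be $u$ applied to the messages $Y^j$ of the root literals, and let $U=\lim U^j$ in $L^2$.

Keep each non-root clause independently with probability $s$, and let $\mathcal T_s$ be the component of the root. Set
$$V(\alpha)=\alpha\int_0^1\mathbb E\big[\mathbb E[U\mid\mathcal T_s]^2\big]\,ds,\qquad \sigma_k^2=\frac{V(\alpha_*)}{\theta_{\alpha_*}^2}-\alpha_* .$$

**Theorem 1.** *There is $k_0$ such that for every fixed $k\ge k_0$,*
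$$\frac{H_n-\alpha_*n}{\sqrt n}\ \Longrightarrow\ \mathcal N(0,\sigma_k^2).$$
*Moreover $\sigma_k\sim k\ln2/\sqrt2$ as $k\to\infty$.*

Equivalently, a random formula with $\lfloor\alpha_*n+x\sigma_k\sqrt n\rfloor$ clauses is satisfiable with probability tending to $\int_x^\infty e^{-t^2/2}dt/\sqrt{2\pi}$. So the rescaled curves coincide for all large $k$, and their common shape differs from the one proposed in [KS].

**Theorem 2.** *Let $k\ge k_0$ and fix $\alpha\in[\alpha_0,\alpha_*)$. In a formula with $\mathrm{Po}(\alpha n)$ clauses, with high probability, "Hamming distance at most $n/4$" is an equivalence relation on solutions. Its number of classes $Z$ satisfies*
$$\frac{\ln Z-n\Sigma(\alpha)}{\sqrt n}\ \Longrightarrow\ \mathcal N(0,V(\alpha)).$$

Our $k_0$ is very large, and small $k$ remains open.

**Method and credit.** The number of clusters decreases as clauses arrive, vanishes exactly at $H_n$, and obeys exact identities when a variable is deleted. Section 4 shows that a typical cluster looks like a subcube on a few random variables. Section 5 deduces that survey propagation computes ratios of cluster counts. Sections 6 and 7 sum the logarithms of these ratios.

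Several ingredients adapt known ideas.

- The first-moment geometry follows [MoZ, AR].
- Lemma 8 is a rigorous counterpart of the "bug proliferation" stability test of [MMZ].
- Section 5 is in the spirit of Talagrand's high-temperature cavity method [Ta] and Weitz's telescoping recursion [We].
- Section 6 uses the Aizenman–Sims–Starr scheme [ASS].
- A martingale variance was computed from two correlated formulas, for 2-SAT, in [C+].

The only result on random $k$-SAT that we assume is due to Achlioptas and Peres [AP]: at any fixed density below $2^k\ln2-(k+1)\frac{\ln2}{2}-1-o_k(1)$, a random formula is satisfiable with high probability.

## 2. Preliminaries

Put
$$r=k-1,\quad \epsilon=k^{-10},\quad L=8^k,\quad N=n^{1/1000},\quad P=10^6,\quad\kappa=10^{-5}.$$
The exponent $p$ always lies in $[1.1,10^4]$. We take $k$ large and then $n$ large. The letter $K$ denotes absolute constants, and $o_k(1)\to0$ as $k\to\infty$. Constants $C$ and $O(\cdot)$ may depend on $k$.

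An event is **rare** if its probability is $O(n^{-0.99})$. Outside a rare event, a uniform clause can be coupled with independent uniform literals. Its density relative to them is at most $1+O(1/n)$.

### A Poisson inequality

Let $f$ be a square-integrable function of a Poisson process of total intensity $m\ge1$, and let $D_cf$ be its change when a point $c$ is added. Give the points uniform labels in $[0,1]$. Let $\mathcal F_s$ be generated by the points with label below $s$, and let $\tilde\Pi$ be the compensated process. The martingale representation [LP] is
$$f-\mathbb Ef=\int\mathbb E[D_cf\mid\mathcal F_s]\,\tilde\Pi(ds,dc).\tag{1}$$
For predictable $g$, the moment $\mathbb E|\int g\,d\tilde\Pi|^q$ is at most a constant times $\mathbb E\int|g|^q$ when $1\le q\le2$. When $q\ge2$ it is at most a constant times $\mathbb E[(\int g^2)^{q/2}+\int|g|^q]$; see [MR]. By Jensen's inequality, for an independent random point $c$,
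$$\|f-\mathbb Ef\|_q\le K\,m^{1/\min(q,2)}\,\|D_cf\|_q\qquad(1\le q\le P).\tag{2}$$
This extends to integrable $f$ by truncation.

### The recursion

On nonnegative arguments, direct calculation gives
$$0\le G\le a,\quad |G_a|,|G_b|\le1,\quad 0\le G_a+G_b\le e^{-a},\quad 0\le\partial_iu\le\prod_{j\ne i}y_j,\quad u\le\min_iY_i.\tag{3}$$

Call $\nu$ **balanced** if $\mathbb E|y-\frac12|\le k^{-4}$. Then every fixed norm of $y-\frac12$ is $o_k(1)$. For $q=y_1\cdots y_r$ we have $d\,\mathbb Eq=k\ln2+o_k(1)$ and $d\,\mathbb Eq^2\le Kk2^{-k}$. Hence
$$\mathbb P\big(|A-d\,\mathbb Eq|>2^{-k/4}\big)\le2^{-k/4},\qquad\|e^{-A}\|_p\le K2^{-k}.\tag{4}$$
For the first bound, use $q\le u\le q+q^2$ when $q\le\frac12$, Chebyshev's inequality for $\sum q$, and Markov's inequality for $\sum q^2$. For the second, use $\mathbb Ee^{-pA}=\exp(-d\,\mathbb E[1-(1-q)^p])$.

Since $1-e^{-G(a,b)}=(e^a-1)/(e^a+e^b-1)$, (4) shows that $T_\alpha\nu$ satisfies $\mathbb E|y-\frac12|\le k^{-5}$. In particular it is balanced.

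Set $\lambda_p=2^{-k/4}$ for $p\ge2$ and $\lambda_p=\frac14$ for $p<2$. Since $2^{1/1.1}\cdot0.52<1$ and $\sqrt2\cdot0.52<2^{-1/4}$, for large $k$ we have
$$K\big(d^{1/\min(p,2)}+k\big)\,0.52^k\le\lambda_p.\tag{5}$$

**Lemma 3.** *Let $(Y,\tilde Y)$ have balanced marginals with finite $p$th moments. Feed i.i.d. copies of this pair into the recursion, using common Poisson counts. Then*
$$\|G(A,A')-G(\tilde A,\tilde A')\|_p\le\lambda_p\|Y-\tilde Y\|_p.$$

*Proof.* By (3) and independence, one clause has $\|u-\tilde u\|_p\le0.52^k\|Y-\tilde Y\|_p$. Let $m=\mathbb E(A-\tilde A)$, so $|m|\le d\|u-\tilde u\|_p$. Integrating (3) along a segment bounds the difference of the two values of $G$ by
$$|A-\tilde A-m|+|A'-\tilde A'-m|+|m|(e^{-A}+e^{-\tilde A}).$$
Apply (2), (4) and (5). ∎

Write $\mathsf W_p$ for Wasserstein distance. Lemma 3 gives the balanced fixed point $\nu_\alpha$ and the bound $\|U-U^j\|_p\le C2^{-kj/4}$. It also gives
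$$\mathsf W_p(\nu,\nu_\alpha)\le2\,\mathsf W_p(\nu,T_\alpha\nu)\quad\text{for balanced }\nu\text{ with finite }p\text{th moment}.\tag{6}$$

**Lemma 4.** *For every $\nu$ with finite mean,*
$$|\theta(\nu)-\theta_\alpha|\le C\,\mathsf W_1(\nu,\nu_\alpha),\qquad|\mathcal B_\alpha(\nu)-\Sigma(\alpha)|\le C\,\mathsf W_1(\nu,\nu_\alpha)^2.$$
*Also $|\theta_\alpha-\theta_{\alpha'}|\le C|\alpha-\alpha'|^{0.9}$ and $\Sigma'(\alpha)=-\theta_\alpha\le-2^{-k-1}$.*

*Proof.* The first bound follows from (3). For the second, put $g(a,b)=G(a,b)-a=\ln(e^{-a}+e^{-b}-e^{-a-b})$. Then
$$g\big(a+u(Y_1,\dots,Y_r),b\big)-g(a,b)=-u\big(G(b,a),Y_1,\dots,Y_r\big).\tag{7}$$
Differentiate $\mathcal B_\alpha$ at $\nu_\alpha$ along the segment towards $\nu$. By (7) and the fixed point equation, the term $\mathbb Eg$ contributes
$$-2dr\int\mathbb E\,u(Y,Y_2,\dots,Y_k)\,(\nu-\nu_\alpha)(dY).$$
The term $r\alpha\theta$ contributes $r\alpha k=2dr$ times the same integral. So the derivative vanishes.

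Given the Poisson counts, both $g(A,A')$ and $-u$ have the form $\ln z$. Here $z$ is the probability of an increasing event for independent bits with means $t_i=e^{-Y_i}$. Thus $|t_i\partial_{t_i}z|\le z$ and $|t_it_j\partial_{t_i}\partial_{t_j}z|\le z$, so $|\partial_{Y_i}\partial_{Y_j}\ln z|\le2$ for $i\neq j$. The second derivative along the segment is therefore at most $C\,\mathsf W_1(\nu,\nu_\alpha)^2$ in absolute value. This proves the second bound.

Coupling the Poisson counts and using (6) with $p=1.1$ gives $\mathsf W_1(\nu_\alpha,\nu_{\alpha'})\le C|\alpha-\alpha'|^{0.9}$. This proves the bound on $\theta_\alpha-\theta_{\alpha'}$. Together with the quadratic bound, it lets us hold $\nu_\alpha$ fixed when differentiating $\Sigma$. Then (7) gives $\Sigma'=-k\theta_\alpha+r\theta_\alpha$. Finally, $\theta_\alpha\ge(\mathbb Ey)^k\ge2^{-k-1}$. ∎

## 3. Clusters and costs

Let $\Phi=\Phi(n,\alpha)$ have $\mathrm{Po}(\alpha n)$ uniform $k$-clauses. For a set $I$ of variables, $\Phi-I$ is obtained by deleting $I$ and all clauses that meet $I$.

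Call a formula **clustered** if the following two conditions hold.

- Any two solutions have relative Hamming distance in $[0,\epsilon]\cup[\frac12-\epsilon,\frac12+\epsilon]$. The equivalence classes of "distance at most $\epsilon$" are the **clusters**.
- In each cluster, at most a fraction $2\epsilon$ of the variables are **free**, meaning non-constant. The others are **frozen**.

A literal is free when its variable is. Adding clauses preserves being clustered.

**Lemma 5.** *With probability $1-e^{-\Omega(n)}$, every $\Phi-I$ with $|I|\le\sqrt n$ is clustered.*

*Proof.* There are $e^{o(n)}$ such sets $I$, and each $\Phi-I$ has density $\alpha+o(1)$. So it suffices to treat one formula, with $\alpha2^{-k}$ within $2k2^{-k}$ of $\ln2$. Let $\mathrm{Ent}$ denote binary entropy in nats.

The expected number of pairs of solutions at distance $\delta$ has exponential rate at most
$$\mathrm{Ent}(\delta)-\big(1-(1-\delta)^k\big)\ln2+Kk2^{-k}.$$
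For $\epsilon\le\delta\le k^{-1/2}$ this is negative, because $\mathrm{Ent}(\delta)\le\delta(1+10\ln k)$ and $1-(1-\delta)^k\ge\sqrt k\,\delta/2$. For $\delta\ge k^{-1/2}$ with $|\delta-\frac12|\ge\epsilon$, it is at most $-2\epsilon^2+e^{-\sqrt k}+Kk2^{-k}<0$.

Call a set $D$ of variables *closed* for a solution $\sigma$ if there is no clause that has exactly one variable in $D$ and is satisfied by that variable alone. The set on which $\sigma$ differs from another solution is closed. Unions of closed sets are closed. So a cluster with more than $2\epsilon n$ free variables yields a closed set of size $\delta n$ with $\delta\in[\epsilon,2\epsilon]$, by adding difference sets one at a time. The expected number of such pairs $(\sigma,D)$ has rate at most
$$\mathrm{Ent}(\delta)-k\delta(1-\delta)^{k-1}\ln2+Kk2^{-k}<0.\qquad∎$$

We identify a literal, clause or collection of clauses with the set of assignments satisfying it. For a formula $\Psi$ and sets of assignments $W,\Gamma$, put
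$$Z(W)=\#\{\text{clusters meeting }W\},\qquad F(W)=\ln\max(Z(W),L),$$
$$X(\Gamma\mid W)=F(W)-F(W\cap\Gamma)\in[0,n].$$
We call $X(\Gamma\mid W)$ the **cost** of $\Gamma$. We omit $W$ when it is the set of all assignments, and add the formula as a subscript when needed.

Set $Z\equiv0$ if $\Psi$ is not clustered. We suppress the exponentially small errors caused by Lemma 5, except in Lemma 8, where they must be weighted.

### Systems and exposure

A **system of size at most $b$** is a pair $(\Psi,R)$. Here $\Psi=\Phi-I$ for a deterministic $I$. The side condition $R$ is a deterministic set of assignments that depends only on a set $B$ of variables, and $|I|+|B|\le b$. All statements below are uniform over $\alpha\in[\alpha_0,\alpha_1]$ and over systems of size at most $N^4$.

Suppose we **expose** a small set $J$ of variables, meaning that we reveal all clauses meeting $J$. The set $J$ may be grown adaptively. Given what is revealed, $\Psi-J$ is still a Poisson formula with the original intensity.

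By the gap in distances, restriction of assignments sends each cluster of $\Psi$ into a cluster of $\Psi-J$, and distinct clusters into distinct clusters. Let $W$ be determined by the revealed data. Let $R'$ consist of the assignments off $J$ that extend to a member of $W$ satisfying the revealed clauses. Then
$$Z_\Psi(W\cap\Gamma)=Z_{\Psi-J}(R'\cap\Gamma)\quad\text{whenever }\Gamma\text{ does not involve }J.\tag{8}$$
Conditionally on the revealed data, $(\Psi-J,R')$ is again a system.

Let $\ell$ be a literal of a variable $v$, and let $\Psi'=\Psi-v$, with associated $Z',F',X'$. Let $S$ consist of the clauses containing $\neg\ell$, with that literal removed. Define $S'$ in the same way from $\ell$.

Then $S$ and $S'$ are independent of each other and of $\Psi'$. Each is a **bundle**, a Poisson collection of uniform $r$-clauses. Its mean is $d+O(b/n)$, which we write as $d$ in estimates.

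Put $*_v=S\cap S'$. A solution lies in $*_v$ exactly when it stays a solution after $v$ is flipped. For $v\notin B$,
$$Z(R\cap\ell)=Z'(R\cap S),\qquad Z(R\cap\neg\ell)=Z'(R\cap S'),$$
$$Z(R\cap*_v)=Z'(R\cap S\cap S'),\qquad Z(R)\le Z'(R).\tag{9}$$

**Lemma 6.** *Fix a clustered formula and any $W$ with $Z(W)\ge L$.*

*(a) For a uniform literal $\ell$ with variable $v$,*
$$\mathbb E\Big|\frac{Z(W\cap\ell)}{Z(W)}-\frac12\Big|\le k^{-5},\qquad\mathbb E\,\frac{Z(W\cap*_v)}{Z(W)}\le2\epsilon.$$

*(b) If $Z(W)\ge L^2$ and $S,S'$ are fresh independent bundles, then $X(S\mid W\cap S')=k\ln2+o_k(1)$ with probability $1-o_k(1)$.*

*Proof.* Choose a representative in $W$ of each cluster that meets $W$.

(a) Let $m_\ell$ be the fraction of representatives satisfying $\ell$. Their pairwise distances give $\mathbb E(2m_\ell-1)^2\le2\epsilon+1/L$. Let $s_v$ be the fraction of these clusters in which $v$ is free, so $\mathbb Es_v\le2\epsilon$. The first ratio lies in $[m_\ell,m_\ell+s_v]$, and the second is at most $s_v$.

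(b) Add $\mathrm{Po}(m)$ uniform $r$-clauses, where $m\in\{d,2d\}$, and put $a=e^{-m2^{-r}}\ge4^{-k}/2$. One representative survives with probability $a$. Two distinct ones survive with probability at most $a^2\exp(m2^{-r}(\frac12+\epsilon)^r)=(1+o_k(1))a^2$. By Chebyshev's inequality, $(1+o_k(1))aZ(W)$ representatives survive with probability $1-o_k(1)$.

A cluster survives only if no new clause has all its literals frozen false. This has probability at most $(1+o_k(1))a$. So the expected number of clusters that survive without their representative is $o_k(1)aZ(W)$. Apply Markov's inequality, and compare the counts after adding one bundle and after adding both. ∎

**Lemma 7.** *For a uniform $r$-clause, a uniform $k$-clause or a bundle $\Gamma$, independent of $\Psi$, we have $\|X(\Gamma\mid R)\|_P\le C$. For uniform $\ell$ and $\Gamma\in\{\ell,*_v\}$, we have $\|X(\Gamma\mid R)\mathbf 1_{v\notin B}\|_P\le C$.*

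*Proof.* Let $a(b)$ be the supremum of $\mathbb E[X(*_v\mid R)^P;\,v\notin B]$ over systems of size at most $b$. Note that $X(\ell\mid R)\le X(*_v\mid R)$ for $v\notin B$.

A clause costs no more than any of its literals or subclauses. Given $\Psi$, a uniform literal costs more than $2$ with probability at most $3k^{-5}$. This follows from Lemma 6(a), since all costs vanish when $Z(R)<L$. So for a uniform $r$-clause $c$ and $b\le\sqrt n$,
$$\mathbb EX(c\mid R)^P\le2^P+2n^P(2b/n)^r+2r(3k^{-5})^{r-1}a(b).$$
The middle term covers clauses lying entirely in $B$, and is $O(1)$.

By (9), $X(*_v\mid R)\le X'(S\cap S'\mid R)$. The right side is a sum of $D\sim\mathrm{Po}(2d)$ successive clause costs. If $D\le N/k$, each is a cost in a system of size at most $b+N$. The event $D>N/k$ contributes $o(1)$. Apply Minkowski's inequality given $D$, and use $\mathbb ED^P\le4^{kP}$:
$$a(b)\le C+4^{kP}\,2r(3k^{-5})^{r-1}a(b+N)\le C+\tfrac12a(b+N).$$
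Since $a\le n^P$, iterating $\lceil P\log_2n\rceil$ times gives $a(N^4+N)\le C$. All the claims follow. ∎

## 4. Clusters look like subcubes

Let $\mu_W$ be the uniform measure on clusters meeting $W$, or the zero measure if there are none. A *$v$-edge* is a pair of assignments that differ only at $v$.

**Lemma 8.** *For a uniform variable $v$,*
$$\mathbb E\,\mu_R\{\mathcal C:\ v\text{ is free in }\mathcal C,\text{ but }\mathcal C\cap R\text{ contains no }v\text{-edge}\}=O(n^{-0.99}).$$

*Proof.* Take further independent uniform literals $\ell_1,\dots,\ell_m$, and put $\Lambda=\ell_1\cap\dots\cap\ell_m$. Call $\mathcal C$ *bad* if $\ell_1,\dots,\ell_m,v$ are all free in $\mathcal C$, and $\mathcal C\cap R\cap\Lambda$ is nonempty but contains no $v$-edge. Let $\delta_m(b)$ be the supremum of $\mathbb E\mu_R(\text{bad})$ over systems of size at most $b$. Clearly $\delta_m(b)\le(2\epsilon)^m$. We must bound $\delta_0$.

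Discard the cases where $v$ lies in $B$ or occurs in $\Lambda$, where $v$ has more than $N/k$ clauses, or where $\Psi'$ is not clustered. Since the $\ell_i$ must still be free, these cases contribute at most $C(2\epsilon)^m(b+m+1)/n$.

Let $\mathcal C'$ be the cluster of $\Psi'$ that contains the restriction of a bad $\mathcal C$. The set $\mathcal C'\cap R\cap\Lambda$ meets $S$ or $S'$. By symmetry, at the price of a factor $2$, assume it meets $S'$. Put
$$R'=R\cap S',\qquad\mathcal K=\mathcal C'\cap R'\cap\Lambda\ne\emptyset.$$
Then three things hold:

- The $\ell_i$ are free in $\mathcal C'$.
- $\mathcal C'$ meets $S$, because $v$ is free in $\mathcal C$.
- $\mathcal K\cap S=\emptyset$, because there is no $v$-edge.

The map $\mathcal C\mapsto\mathcal C'$ is injective and $Z'(R')\le Z(R)$. So it suffices to bound the $\mu_{R'}$-measure, in $\Psi'$, of the clusters $\mathcal C'$ with these properties. This measure does not depend on $S$. We may therefore fix everything else, including $\mathcal C'$, and average over $S$.

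First, $S$ contains no clause whose literals are all frozen false in $\mathcal C'$. This has probability at most $\exp(-d(\frac12-\epsilon)^r+o(1))\le2^{1-k}$.

Independently of that event, consider the clauses of $S$ that have a free literal and no frozen true literal. Select the first free literal of each. The selected literals form a Poisson process on the free literals. Its intensity is at most $2dr(\frac12+\epsilon)^{r-1}\le k^3$ times the uniform probability measure on all literals.

No member of $\mathcal K$ satisfies all the selected literals. Take a minimal such subfamily $\ell'_1,\dots,\ell'_{j+1}$, where $j\ge0$. Then $\mathcal K\cap\ell'_1\cap\dots\cap\ell'_j$ is nonempty, and it contains no edge at the variable of $\ell'_{j+1}$. This is the bad event with $m+j$ literals in the system $(\Psi',R')$. Bounding its probability by the expected number of such subfamilies gives
$$\delta_m(b)\le C(2\epsilon)^m\frac{b+m+1}{n}+2^{2-k}\sum_{j\ge0}k^{3(j+1)}\,\delta_{m+j}(b+N).$$

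Let $\delta(b)=\sup_m(4\epsilon)^{-m}\delta_m(b)\le1$. Since $4\epsilon k^3\le\frac12$, we get $\delta(b)\le C(b+1)/n+\frac12\delta(b+N)$. Iterating $\lceil\log_2n\rceil$ times gives $\delta(b)\le C(b+N)/n$. ∎

A **pin** at $v$ is one of the sets $\ell$, $\neg\ell$, $*_v$. Define $\chi_{\mathcal C}(\ell)=\mathbf 1\{\mathcal C\text{ meets }\ell\}$ and $\chi_{\mathcal C}(*_v)=\mathbf 1\{v\text{ is free in }\mathcal C\}$. Then
$$1-\chi_{\mathcal C}(\ell)=\chi_{\mathcal C}(\neg\ell)-\chi_{\mathcal C}(*_v).\tag{10}$$

**Corollary 9.** *Let $\ell_1,\dots,\ell_k$ be independent uniform literals, with variables $v_i$. Let $\pi_i$ be a pin of prescribed type at $v_i$, and put $W_i=R\cap\pi_1\cap\dots\cap\pi_i$. Then*
$$\mathbb E\,\mu_{W_{i-1}}\big\{\mathcal C:\ \mathbf 1\{\mathcal C\text{ meets }W_i\}\ne\chi_{\mathcal C}(\pi_i)\big\}=O(n^{-0.99}),$$
*and the event $X(\pi_i\mid W_{i-1})>N$ is rare.*

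*Proof.* The two indicators can differ only if $v_i$ is free in $\mathcal C$ and $\mathcal C\cap W_{i-1}$ contains no $v_i$-edge. Expose $v_1,\dots,v_{i-1}$. Outside a rare event, $v_i$ is not exposed, is not in $B$, and lies in no revealed clause. Then both properties pass to the restricted cluster, with the side condition $R'$ of (8). Apply Lemmas 8 and 7 to the resulting system. ∎

## 5. Survey propagation computes the costs

Let $h=\lfloor\log_2N/(2k)\rfloor$. By Minkowski's inequality, generation $j$ of $\mathcal T$ has size at most $k2^{1.1kj}$ in $L^P$. So it is rare for its first $h$ generations to contain more than $N$ variables.

Breadth-first exploration now gives the following, outside a rare event. The depth-$h$ neighbourhoods in $\Psi$ of up to $2k$ independent uniform variables agree with independent copies of the tree below a variable of $\mathcal T$. They have at most $N$ variables each, and they avoid any prescribed set of $N^4$ variables. Indeed, there are $O(N)$ exploration steps, each with error $O(N^4/n)$.

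For $j\le h$, define the **local message** $Y^j_\ell(\Psi)$ by running the recursion on the depth-$j$ neighbourhood of $\ell$. Use the value $\ln2$ if that neighbourhood is not a tree with at most $N$ variables. By (3), $Y^j_\ell\le N$. By the coupling for two variables and Chebyshev's inequality, the empirical law of $Y^j_\ell$ over all literals is balanced outside a rare event.

Also put $Y^\infty_\ell(\Psi)=X_\Psi(\ell)$, the true cost without side condition. By Lemma 6(a), its empirical law is balanced whenever $Z\ge2L$.

Write
$$\rho(a,b)=\min(1,|a-b|),\qquad \eta_p=n^{-0.99/p},\qquad\mathcal L_b(W)=\{F(W)\ge n^{1/10}-b\}.$$
For $Y\in\{Y^0,\dots,Y^h,Y^\infty\}$ and uniform $\ell$, define
$$\Delta_p(Y,b)=\sup_{\text{systems of size}\le b}\big\|\rho\big(X(\ell\mid R),Y_\ell\big)\,\mathbf 1_{\mathcal L_b(R)}\big\|_p.$$
A rare event changes such a norm by $O(\eta_p)$.

**Proposition 10.**

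*(a) For $p=10^4$ and $j\le h$, $\ \Delta_p(Y^j,N^3)\le2^{-kj/4}+C\eta_p$.*

*(b) $\Delta_{1.1}(Y^\infty,N^{2.5})\le Cn^{-0.9}$.*

Since $2^{-kh/4}=O(N^{-1/8})$, part (a) and Markov's inequality imply that, for systems of size at most $N^3$,
$$|y^\infty_\ell-y^h_\ell|\le0.001\quad\text{on }\mathcal L_{N^3}(R),\text{ outside a rare event.}\tag{11}$$

The next two lemmas are used twice. We first use them with local $Y$ and $b\le2N^3$, which proves (a) and hence (11). We then use them with $Y=Y^\infty$ and $b\le N^3/2$. Only the second use needs (11).

For a clause $c=(\ell_1,\dots,\ell_m)$, put $\bar u(c)=u(Y_{\ell_1},\dots,Y_{\ell_m})$.

**Lemma 11 (clauses).** *For a system of size at most $b$ and a uniform clause $c$ of length $m\in\{r,k\}$,*
$$\big\|\rho\big(X(c\mid R),\bar u(c)\big)\mathbf 1_{\mathcal L_b(R)}\big\|_p\le0.52^k\,\Delta_p(Y,b+N^2)+C\eta_p.$$

*Proof.* We may take the $\ell_i$ independent. Write $\Delta=\Delta_p(Y,b+N^2)$ and $\mathcal L=\mathcal L_{b+N^2}$. On $\mathcal L_b(R)$, outside a rare event, Corollary 9 gives $\mathcal L(W)$ for every $W$ obtained from $R$ by pins at $v_1,\dots,v_m$. The costs below are then exact logarithms of ratios of counts.

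*Decoupling.* Fix $j$. Let $W$ use only pins at variables $v_i$ with $i\ne j$. Let $f\ge0$ be a bounded function of the local messages at the variables $v_i$, $i\ne j$. We claim that
$$\big\|f\,\rho\big(X(\ell_j\mid W),Y_{\ell_j}\big)\mathbf 1_{\mathcal L(W)}\big\|_p\le2\|f\|_p\,\Delta+C\eta_p,\tag{12}$$
and likewise for $\neg\ell_j$.

Explore the depth-$h$ neighbourhoods of the $v_i$, $i\ne j$, and let $J$ be the exposed set. This determines $f$ and $W$. Outside a rare event, it leaves a system $(\Psi-J,R')$ of size at most $b+N^2$, in which $\ell_j$ is uniform.

If $Y$ is local, then $Y_{\ell_j}(\Psi)=Y_{\ell_j}(\Psi-J)$ outside a rare event. So (12) follows from (8) by conditioning on the exploration.

If $Y=Y^\infty$, then (8) gives $Y_{\ell_j}(\Psi)=X_{\Psi-J}(\ell_j\mid R'')$ for a side condition $R''\supseteq R'$. Compare both costs with $X_{\Psi-J}(\ell_j)$. This proves (12).

*Weights.* Put $\bar w(\neg\ell)=1-y_{\neg\ell}$ and $\bar w(*_v)=1-y_\ell-y_{\neg\ell}$, so that $y_\ell=\bar w(\neg\ell)-\bar w(*_v)$.

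On $\mathcal L_b(R)$, outside a rare event, the quantities $y_{\ell_i}$, $\bar w(\neg\ell_i)$ and $|\bar w(*_{v_i})|$ are at most certain bounded functions of the local messages at $v_i$. On the tree these functions have $L^{10p}$ norms at most $0.505$, $0.505$ and $0.005$ respectively. For local $Y$ this follows from balance, and for $Y^\infty$ we also use (11). By the tree coupling, these functions are independent for different $i$, up to a rare event.

Let $\bar q=\prod_iy_{\ell_i}$. We split according to its size.

*Case $\bar q\le\frac12$.* Put $q=1-Z(R\cap c)/Z(R)$. Then $\rho(X(c\mid R),\bar u(c))\le4|q-\bar q|$.

The number $q$ is the $\mu_R$-measure of the clusters that miss every $R\cap\ell_i$. By Corollary 9 and (10),
$$q=\sum_\pi\pm\prod_{i=1}^mw_i+e,\qquad\bar q=\sum_\pi\pm\prod_{i=1}^m\bar w(\pi_i),\qquad w_i=\frac{Z(W_i)}{Z(W_{i-1})}.$$
The sums run over $\pi_i\in\{\neg\ell_i,*_{v_i}\}$, with a factor $-1$ for each $*$. The error $e$ is bounded, and $\mathbb E|e|=O(n^{-0.99})$. For each $\pi$, telescope:
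$$\prod_iw_i-\prod_i\bar w(\pi_i)=\sum_j\Big(\prod_{i<j}\bar w(\pi_i)\Big)\big(w_j-\bar w(\pi_j)\big)\prod_{i>j}w_i.$$

In term $j$, first integrate out $\ell_m,\dots,\ell_{j+1}$, in that order. By Lemma 6(a), each contributes a factor to the $L^p$ norm of at most $0.505$ for a literal pin and $0.005$ for a $*$ pin.

Next, $|w_j-\bar w(\pi_j)|$ is at most the sum of $\rho(X(\ell\mid W_{j-1}),Y_\ell)$ over $\ell\in\{\ell_j,\neg\ell_j\}$, plus an error of norm $O(\eta_p)$. For a $*$ pin this uses (10) and Corollary 9. Apply (12), with $f$ the product of the local bounds for $i<j$. Summing over $\pi$ and $j$, this case contributes at most
$$Km\,0.51^{m-1}\Delta+C\eta_p.$$

*Case $\bar q>\frac12$.* For $M\subseteq\{1,\dots,m\}$ put $R_M=R\cap\bigcap_{i\in M}\ell_i$. Inclusion–exclusion and Corollary 9 give
$$(1+e)\,Z(R\cap c)=\sum_{M\ne\emptyset}(-1)^{|M|+1}Z(R_M),$$
with $e$ bounded and $\mathbb E|e|=O(n^{-0.99})$. To see that the error is relative to $Z(R\cap c)$, take a cluster that meets each $R\cap\ell_i$, $i\in M$, but misses $R_M$. It is exceptional in Corollary 9 at a step after the first, and at such a step $W_{i-1}\subseteq R\cap c$.

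Let $\zeta=\sum_M\sum_{j\notin M}\rho(X(\ell_j\mid R_M),Y_{\ell_j})$. If $\zeta\le2^{-m-2}$, then each $Z(R_M)/Z(R)$ is within a factor $e^{\pm\zeta}$ of $\prod_{i\in M}(1-y_{\ell_i})$. For $M\ne\emptyset$ these products are at most $1-\bar q$, and their signed sum equals $1-\bar q$. Therefore, whether or not $\zeta$ is small,
$$\rho\big(X(c\mid R),\bar u(c)\big)\le2^{m+2}\zeta+2|e|.$$

In the term $(M,j)$ of $\zeta$, use $\mathbf 1\{\bar q>\frac12\}\le(2\prod_{i\ne j}y_{\ell_i})^{10}$ and apply (12). This case contributes at most
$$Km\,4^m\,0.505^{10(m-1)}\Delta+C\eta_p.$$
Adding the two cases proves the lemma. ∎

**Lemma 12 (variables).** *Take a system of size at most $b$ and a uniform literal $\ell$. Put $\bar A=\sum_{c\in S}\bar u(c)$ and $\bar A'=\sum_{c\in S'}\bar u(c)$, with $Y$ computed in $\Psi'=\Psi-v$. Then*
$$\big\|\rho\big(X(\ell\mid R),G(\bar A,\bar A')\big)\mathbf 1_{\mathcal L_b(R)}\big\|_p\le\lambda_p\,\Delta_p(Y,b+2N^2)+C\eta_p.$$

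*Proof.* We may assume $v\notin B$. Let $\mathcal E$ be the event that $F'(R)\ge n^{1/10}-b$ and that $Y(\Psi')$ has a balanced empirical law. It depends only on $\Psi'$, and it contains $\mathcal L_b(R)$ up to a rare event. By Lemma 7, $X'(S\cap S'\mid R)\le N$ outside a rare event.

Put $A=X'(S\mid R\cap S')$ and $A'=X'(S'\mid R\cap S)$. By (9), (10) and Corollary 9,
$$(1+e)Z(R)=Z'(R\cap S)+Z'(R\cap S')-Z'(R\cap S\cap S'),$$
with $0\le e\le1$ and $\mathbb Ee=O(n^{-0.99})$. Divide by $Z'(R\cap S)$. On $\mathcal E$, outside a rare event, this gives
$$X(\ell\mid R)=G(A,A')-\ln(1+e).$$

Let $\xi=0.52^k\Delta_p(Y,b+2N^2)+C\eta_p$. Let $W$ be $R$ intersected with some of the clauses of $S$ and $S'$, chosen independently of $\Psi'$. For a fresh clause $c$, Lemma 11 gives
$$\big\|\rho\big(X'(c\mid W),\bar u(c)\big)\mathbf 1_{\mathcal E}\big\|_p\le\xi.\tag{13}$$

Let $Q$ and $Q'$ be $A-\bar A$ and $A'-\bar A'$, clipped to $[-1,1]$. By symmetry they have the same conditional mean $m=\mathbb E[Q\mid\Psi']$. On $\mathcal E$ we have $|m|\le\frac12$, by Lemma 6(b) and (4). Adding the clauses of $S$ one at a time and using (13) gives
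$$\|m\mathbf 1_{\mathcal E}\|_p\le d\,\xi.$$

Adding a clause $c$ to $S$ changes $A-\bar A$ by $X'(c\mid R\cap S\cap S')-\bar u(c)$. Adding it to $S'$ changes $A-\bar A$ by $X'(c\mid R\cap S\cap S')-X'(c\mid R\cap S')$. So (2), applied given $\Psi'$, together with (13) yields
$$\|(Q-m)\mathbf 1_{\mathcal E}\|_p\le Kd^{1/\min(p,2)}\xi.$$
The same bound holds for $Q'$.

On $\mathcal E$ we have
$$\rho\big(G(A,A'),G(\bar A,\bar A')\big)\le2|Q-m|+2|Q'-m|+3|m|e^{-\bar A}.$$
If clipping occurs, this holds because $|m|\le\frac12$ makes the right side at least $1$. Otherwise it follows by integrating (3) along a segment. By (4), applied given $\Psi'$, the last term has norm at most $Kk\xi$ on $\mathcal E$. Now use (5). ∎

*Proof of Proposition 10.* For $Y=Y^j$ with $j<h$, we have $G(\bar A,\bar A')=Y^{j+1}_\ell(\Psi)$ outside a rare event. Hence
$$\Delta_p(Y^{j+1},b)\le2^{-k/4}\Delta_p(Y^j,b+2N^2)+C\eta_p.$$
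Since $\Delta_p\le1$, iteration gives (a).

For (b), take $p=1.1$. Apply Lemma 12 both to $R$ and to the trivial side condition. The quantity $G(\bar A,\bar A')$ is the same in both, so
$$\Delta_{1.1}(Y^\infty,b)\le\tfrac12\Delta_{1.1}(Y^\infty,b+2N^2)+Cn^{-0.9}.$$
Iterate $\lceil\log_2n\rceil$ times. ∎

## 6. The mean of the logarithmic cluster count

Let $f(n,\alpha)=\mathbb EF_{\Phi(n,\alpha)}$. By (2) and Lemma 7, $\|F_\Phi-f(n,\alpha)\|_P\le C\sqrt n$.

Call $(n,\alpha)$ **safe** if $f(n,\alpha)\ge n^{1/2+\kappa}$. In that case $F_\Phi\ge\sqrt n$ outside a rare event. Deleting variables cannot decrease $F$, and Lemma 7 controls the effect of adding a few random clauses. So, at safe parameters, the indicators $\mathbf 1_{\mathcal L}$ can be dropped in the applications below.

Write $a\approx b$ if $\mathbb E|a-b|=O(n^{-0.89})$. For variables with bounded $P$th moments, truncation at $N$ shows that $\mathbb E\rho(a,b)=O(n^{-0.9})$ implies $a\approx b$.

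In this section $Y=Y^\infty$. All costs and their approximations have bounded $P$th moments, by Lemma 7 and (3). Let $\nu_\Psi$ be the empirical law of $X_\Psi(\ell)$ over literals $\ell$.

**Lemma 13.** *If $(n,\alpha)$ is safe, then $\mathbb E\,\mathsf W_1(\nu_{\Phi-v},\nu_\alpha)^2=O(n^{-0.8})$.*

*Proof.* Take independent uniform literals $\ell_1,\ell_2$. Put $\Psi=\Phi-\{v_1,v_2\}$ and $\nu=\nu_\Psi$. By (8) and Proposition 10(b),
$$\mathsf W_1(\nu,\nu_\Phi)\approx0,\qquad\mathsf W_1(\nu,\nu_{\Phi-v_1})\approx0.\tag{14}$$

Expose $v_2$ and apply Lemma 12 to $\ell_1$, and then reverse the roles. Outside a rare event, the four bundles can be coupled with independent bundles of independent literals. We obtain variables $G_i\approx X_\Phi(\ell_i)$ which, given $\Psi$, are independent with law $T_\alpha\nu$. Put
$$\mathcal J=\int_0^N\big(T_\alpha\nu[0,s]-\nu[0,s]\big)^2ds.$$
By conditional independence,
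$$\mathbb E\mathcal J=\mathbb E\int_0^N\prod_{i=1}^2\big(\mathbf 1\{G_i\le s\}-\nu[0,s]\big)\,ds.$$
Replace $G_i$ by $X_\Phi(\ell_i)$ and $\nu$ by $\nu_\Phi$. The integral changes by at most $\sum_i|G_i-X_\Phi(\ell_i)|+2\mathsf W_1(\nu,\nu_\Phi)$. The new integral has mean zero given $\Phi$. So $\mathbb E\mathcal J=O(n^{-0.89})$.

After truncation at $N$, the laws $\nu$ and $T_\alpha\nu$ satisfy $\mathsf W_{1.1}^{1.1}\le N^{0.1}\mathsf W_1\le N^{0.6}\sqrt{\mathcal J}$. The truncation error is negligible by the moment bounds. Jensen's inequality gives
$$\mathbb E\,\mathsf W_{1.1}(\nu,T_\alpha\nu)^2=O(N^2n^{-0.89/1.1})=O(n^{-0.8}).$$
Outside a rare event $\nu$ is balanced, so (6) applies. Hölder's inequality handles the rare event. Finally, (14) and truncation at $N$ transfer the bound from $\nu$ to $\nu_{\Phi-v_1}$. ∎

Put $\mathrm{err}(n,\alpha)=f(n,\alpha)-n\Sigma(\alpha)$.

**Lemma 14.** *Let $0\le s\le2k$ and $\alpha^-=\alpha-s/(n-1)\ge\alpha_0$. Then $|f(n,\alpha)-f(n-1,\alpha^-)|\le C$. If $(n,\alpha)$ is safe, then*
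$$|\mathrm{err}(n,\alpha)-\mathrm{err}(n-1,\alpha^-)|\le C(n^{-0.8}+s\,n^{-0.4}).$$

*Proof.* The formula $\Phi'=\Phi-v$ has $\mathrm{Po}(\alpha(n-k))$ clauses. Adding $\mathrm{Po}(r\alpha-s)$ uniform $k$-clauses turns it into $\Phi(n-1,\alpha^-)$. Also, by (9),
$$F_\Phi-F_{\Phi'}=X_\Phi(\ell)-X_{\Phi'}(S).$$
Lemma 7 now gives the first claim.

Suppose $(n,\alpha)$ is safe. Proposition 10(b) and Lemmas 11 and 12 give $X_\Phi(\ell)\approx G(\bar A,\bar A')$ and $X_{\Phi'}(S)\approx\bar A$. They also show that the total cost of the added $k$-clauses is $\approx\sum_c\bar u(c)$. Hence
$$f(n,\alpha)-f(n-1,\alpha^-)=\mathbb E\,\mathcal B_\alpha(\nu_{\Phi'})-s\,\mathbb E\,\theta(\nu_{\Phi'})+O(n^{-0.89}).$$
By Lemmas 4 and 13, this equals $\Sigma(\alpha)-s\theta_\alpha+O(n^{-0.8}+sn^{-0.4})$. Lemma 4 also gives
$$n\Sigma(\alpha)-(n-1)\Sigma(\alpha^-)=\Sigma(\alpha)-s\theta_\alpha+O(n^{-0.9}).\qquad∎$$

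We start the summation at $\alpha_0$. A uniform $k$-clause destroys a given cluster with probability at least $2^{-k-1}$. So for a clustered formula with $Z$ clusters,
$$\mathbb P\big(\text{still satisfiable after }\mathrm{Po}(t)\text{ more clauses}\big)\le Ze^{-2^{-k-1}t}.\tag{15}$$
By [AP], $\Phi(n,\alpha_0+1)$ is satisfiable with high probability. Thus (15) forces $f(n,\alpha_0)=\Omega(n)$, and $(n,\alpha_0)$ is safe for large $n$. Summing Lemma 14 with $s=0$ gives $\mathrm{err}(n,\alpha_0)=O(n^{0.2})$. In particular $\Sigma(\alpha_0)>0$.

Define $\alpha_*=\sup\{\alpha\in[\alpha_0,\alpha_1]:\Sigma(\alpha)>0\}$, so $\alpha_*>\alpha_0$. We check below that it is a zero of $\Sigma$.

**Proposition 15.** *Fix $\beta\in[\alpha_0,\alpha_*]$. For a sufficiently large constant $n_0$ and $n\ge n_0$, put*
$$\beta_n=\min\big\{\beta,\ \alpha_*-(\alpha_*-\alpha_0)(n_0/n)^{1/2-\kappa}\big\}.$$
*Then $(n,\beta_n)$ is safe, and $f(n,\beta_n)=n\Sigma(\beta_n)+O(n^{0.2})$.*

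*Proof.* We use induction from $\beta_{n_0}=\alpha_0$. Put $a=n_0^{1/2-\kappa}$. The step from $n-1$ to $n$ has $s\le2ka\,n^{-1/2+\kappa}\le2k$.

Suppose all pairs up to $n$ are safe. Summing Lemma 14 gives $|\mathrm{err}(n,\beta_n)|\le Ca\,n^{0.2}$, with $C$ independent of $n_0$. Lemma 4 gives $n\Sigma(\beta_n)\ge c_0a\,n^{1/2+\kappa}$, where $c_0=2^{-k-1}(\alpha_*-\alpha_0)$. By the first claim of Lemma 14,
$$f(n+1,\beta_{n+1})\ge a\,(c_0n^{1/2+\kappa}-Cn^{0.2})-C\ge(n+1)^{1/2+\kappa},$$
provided $n_0$ is large. ∎

Taking $\beta=\alpha_*$ shows that formulas are satisfiable with high probability at densities tending to $\alpha_*$. The expected number of solutions is $\exp(n(\ln2-\alpha2^{-k}))$, so $\alpha_*\le2^k\ln2<\alpha_1$. Since $\Sigma$ is continuous and strictly decreasing, $\alpha_*$ is its unique zero.

## 7. Fluctuations

Write $\bar u^j(c)$ for $\bar u(c)$ computed from $Y^j$. By the tree coupling and the bound $\bar u^j\le N$, its eighth moment is bounded uniformly in $j\le h$.

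We have $|a-b|\le\rho(a,b)(1+|a-b|)$. So Hölder's inequality, Lemmas 7 and 11, and Proposition 10(a) give
$$\big\|(X_\Phi(c)-\bar u^j(c))\,\mathbf 1\{F_\Phi\ge n^{1/10}\}\big\|_2\le C\big(2^{-kj/4}+n^{-9\kappa}\big).\tag{16}$$
This holds for a uniform $k$-clause $c$, uniformly in $j\le h$ and $\alpha\in[\alpha_0,\alpha_1]$.

### Proof of Theorem 2

We show that for every $\beta\in[\alpha_0,\alpha_*]$, with $\Phi=\Phi(n,\beta_n)$,
$$\frac{F_\Phi-n\Sigma(\beta_n)}{\sqrt n}\Longrightarrow\mathcal N(0,V(\beta)).\tag{17}$$
For $\beta<\alpha_*$ we have $\beta_n=\beta$ eventually, and $F_\Phi=\ln Z$ with high probability. So (17) and Lemma 5 give Theorem 2.

By Proposition 15 we may centre at the mean. By (1), $(F_\Phi-\mathbb EF_\Phi)/\sqrt n$ is the terminal value of a martingale with predictable quadratic variation
$$\beta_n\int_0^1\mathbb E_c\Big[\mathbb E[X_\Phi(c)\mid\mathcal F_s]^2\Big]ds,$$
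where $\mathbb E_c$ averages over $c$ only. By Lemma 7, the expected sum of the fourth powers of its jumps is $O(1/n)$. By the martingale central limit theorem [Re], it is enough to show that the quadratic variation tends to $V(\beta)$ in probability.

Fix $j$. By (16) and safety, replacing $X_\Phi$ by $\bar u^j$ changes the quadratic variation by at most $C2^{-kj/4}+o(1)$ in $L^1$. Let $\Phi^1,\Phi^2$ be conditionally independent copies of $\Phi$ given $\mathcal F_s$. The new integrand is the conditional expectation, given $\mathcal F_s$, of
$$\mathbb E_c\big[\bar u^j_{\Phi^1}(c)\,\bar u^j_{\Phi^2}(c)\big].\tag{18}$$

The neighbourhoods of $c$ in $\Phi^1$ and $\Phi^2$ converge jointly to two copies of $\mathcal T$ that share $\mathcal T_s$ and are conditionally independent given it. The neighbourhoods of two independent clauses are asymptotically independent. By these facts and the eighth moment bound, the mean of (18) tends to $\mathbb E[\mathbb E[U^j\mid\mathcal T_s]^2]$ and its variance tends to zero. Integrate over $s$ and let $j\to\infty$. This proves (17). ∎

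### Proof of Theorem 1

Let clauses arrive at rate one. Write $\Phi_t$ for the formula at time $t$, put $F_t=F_{\Phi_t}$, and let $\tilde H$ be the time at which satisfiability is lost.

Take $\beta=\alpha_*$, and put $\theta=\theta_{\alpha_*}$ and $t_n=n\beta_n$. Then $\alpha_*n-t_n=\Theta(n^{1/2+\kappa})$. By Lemma 4, $n\Sigma(\beta_n)=\theta(\alpha_*n-t_n)+o(\sqrt n)$. So (17) says that
$$\frac{t_n+F_{t_n}/\theta-\alpha_*n}{\sqrt n}\Longrightarrow\mathcal N\big(0,V(\alpha_*)/\theta^2\big).\tag{19}$$

*The last clauses.* We claim that $\tilde H=t_n+F_{t_n}/\theta+o_{\mathbb P}(\sqrt n)$.

Put $M=n^{1/2+2\kappa}$ and $\vartheta_t=\mathbb E_cX_{\Phi_t}(c)$, and let $t\in[t_n,t_n+M]$. By the tree coupling, $\mathbb E_c\bar u^h(c)$ has variance $O(n^{-0.9})$ and mean $\theta_{t/n}+O(n^{-9\kappa})$. So (16) with $j=h$ and Lemma 4 give
$$\mathbb E\big[\,|\vartheta_t-\theta|\,;\,F_t\ge n^{1/10}\big]=O(n^{-9\kappa}).$$

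The process $F_t-F_{t_n}+\int_{t_n}^t\vartheta_s\,ds$ is a martingale. Its variance on this interval is $O(M)$, by Lemma 7. Let $\tau$ be the first $t\ge t_n$ with $F_t<n^{1/10}$. Since $Mn^{-9\kappa}=o(\sqrt n)$, Doob's inequality gives
$$\sup_{t_n\le t\le\min(\tau,\,t_n+M)}\big|F_t-F_{t_n}+\theta(t-t_n)\big|=o_{\mathbb P}(\sqrt n).$$

With high probability $F_{t_n}$ has order $n^{1/2+\kappa}=o(M)$, and therefore $t_n<\tau<t_n+M$. Evaluating at $\tau$ gives $\tau=t_n+F_{t_n}/\theta+o_{\mathbb P}(\sqrt n)$.

The formula is satisfiable before $\tau$. At time $\tau$ it has at most $\exp(n^{1/10})$ clusters. By (15), $\tau\le\tilde H\le\tau+n^{1/5}$ with high probability. This proves the claim, so $(\tilde H-\alpha_*n)/\sqrt n$ has the limit (19).

*Removing the Poisson clock.* The time $\tilde H$ is a sum of $H_n$ unit exponentials that are independent of $H_n$. Hence $H_n/n\to\alpha_*$ in probability, and given $H_n$ the variable $(\tilde H-H_n)/\sqrt n$ is asymptotically $\mathcal N(0,\alpha_*)$. For real $z$,
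$$\mathbb E\,e^{iz(\tilde H-\alpha_*n)/\sqrt n}=e^{-\alpha_*z^2/2}\,\mathbb E\,e^{iz(H_n-\alpha_*n)/\sqrt n}+o(1).$$
Thus $(H_n-\alpha_*n)/\sqrt n$ converges to a centred normal law with variance $V(\alpha_*)/\theta^2-\alpha_*=\sigma_k^2$.

*The size of the variance.* Since $\mathbb EU=\theta$,
$$\sigma_k^2=\frac{\alpha_*}{\theta^2}\int_0^1\operatorname{Var}\big(\mathbb E[U\mid\mathcal T_s]\big)\,ds.$$

For the $i$th root literal, $Y^1=G(aD_i,aD_i')$. Here $a=-\ln(1-2^{-r})$, and $D_i,D_i'$ are the independent $\mathrm{Po}(d)$ counts of child clauses of each sign. Hence $\|Y^1-Y^0\|_2\le Kk2^{-k/2}$. Balanced laws satisfy $\|y\|_2^{\,r}\le K2^{-k}$, so Lemma 3 and (3) give
$$\|2^k(U-U^1)\|_2\le Kk^22^{-3k/4}.$$

Taylor expansion gives $2y^1=1+2^{-k}(D_i-D_i')$, up to an error of $L^4$ norm at most $Kk2^{-k}$. Multiplying over the $k$ independent root literals,
$$2^kU=1+2^{-k}\sum_{i=1}^k(D_i-D_i')+e,\qquad\|e\|_2=o_k(1)\,2^{-k/2}.$$
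The conditional expectation of the sum given $\mathcal T_s$ has variance $2kds$. Since $d=k\alpha_*/2$ and $\alpha_*\sim2^k\ln2$, we conclude that
$$\sigma_k^2=(1+o_k(1))\,\alpha_*kd\,4^{-k}=(1+o_k(1))\,\frac{(k\ln2)^2}{2}.$$
In particular $\sigma_k>0$ for large $k$. ∎
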